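\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf Finite-time collapse of a critical traveling wave\\
in the two-dimensional Benjamin -- Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
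\maketitle

\begin{abstract}
We prove that smooth solutions of the two-dimensional Benjamin -- Ono
(Shrira) equation can blow up in finite time. The initial data can be taken
arbitrarily close to the solitary wave in any Sobolev norm.
The wave collapses to a point, and its amplitude grows like
$(T-t)^{-1/(2-\theta)}$, where $\theta\in(0,1)$ is given by a formula in terms
of the ground state. The collapse is a drift along the third vector of the
Jordan chain of the linearization. The proof needs neither a virial estimate
nor numerical input.
\end{abstract}

\section{Introduction and main results}

This paper is about the two-dimensional Benjamin -- Ono equation, also known as
the Shrira equation,
\begin{equation}\label{bo}
\p_t u=\p_1\bigl(|D|u-u^2\bigr),\qquad u=u(t,x)\in\R,\quad x\in\R^2,
\end{equation}
where $D=-i\nabla$ and $|D|=\sqrt{-\Delta}$. It was derived in \cite{Sh} for
long, weakly nonlinear disturbances of a boundary-layer shear flow. For about
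thirty years its solutions have been expected to form point singularities. We
will show that they do.

The flow of (\ref{bo}) conserves the energy and the momentum,
\[
E(u)=\int\Bigl(\frac12\,u|D|u-\frac13u^3\Bigr)dx,
\qquad
\mathscr N(u)=\frac12\int u^2\,dx .
\]
The Cauchy problem is locally well-posed in $H^s$ for $s>5/3$ \cite{HLRRW},
and in fact for $s>3/2$ \cite{Sc}. We only use what the classical energy
method gives: data in $H^\infty=\bigcap_kH^k(\R^2)$ generate a unique
solution, smooth in time with values in $H^\infty$, which continues in either
direction of time as long as its $H^3$ norm stays bounded.

The solitary waves are $u=cQ(c(x-cte_1))$, $c>0$, where $e_1=(1,0)$ and
\[
AQ=Q^2,\qquad A=1+|D|.
\]
The linearization at $Q$ in the moving frame is $\p_1\cH$, with $\cH=A-2Q$.
The following result of Frank, Lenzmann, and Silvestre is all the spectral
information that we need.

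\begin{proposition}[{\cite[Section 3]{FLS}}]\label{prop-fls}
There is a positive radial solution $Q\in H^2\cap C^\infty$ of $AQ=Q^2$ which
optimizes the inequality
$\norm{u}_{L^3}^3\le C\norm{|D|^{1/2}u}_{L^2}^2\norm{u}_{L^2}$ and satisfies
$Q(y)\le C\ip{y}^{-3}$. The operator $\cH$ has exactly one negative
eigenvalue, counted with multiplicity, and
$\ker\cH=\operatorname{span}\{\p_1Q,\p_2Q\}$.
\end{proposition}

The sharp inequality and the conservation laws keep a solution bounded in
$H^{1/2}$ when $\norm{u}_{L^2}<\norm{Q}_{L^2}$. Above this threshold, collapse
was predicted by D'yachenko and Kuznetsov \cite{DK} and, for a paraxial
version of the model, by Pelinovsky and Shrira \cite{PS}. It is seen in the
computations of Ria\~no, Roudenko, and Yang \cite{RRY} and of Oloo and Shrira
\cite{OS}. On the rigorous side, M\'endez and Ria\~no \cite{MR} obtained
instability results from a monotonicity formula. To our knowledge, the
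existence of a solution of (\ref{bo}) that blows up has remained open.

More is known for other $L^2$-critical equations of KdV type. Blow-up for the
quintic KdV equation is described in \cite{Me,MM,MMR}. For the cubic
Zakharov -- Kuznetsov equation in the plane, see \cite{FHRY} and the work of
Chen, Lan, and Yuan \cite{CLY}, which is the closest to ours; a similar result
was obtained independently by Bozgan, Ghoul, and Masmoudi. These proofs rest
on the coercivity of a virial form, which in two dimensions is checked
numerically. Martel and Pilod \cite{MP} constructed a minimal mass blow-up
solution of the one-dimensional modified Benjamin -- Ono equation without such
a form. All these works use well-posedness in the energy space. For
(\ref{bo}) we have neither that nor a virial estimate.

Our starting point is the paper of Comech, Cuccagna, and Pelinovsky \cite{CCP}
on the generalized KdV equation. They call a solitary wave critical if the
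derivative of its momentum with respect to the speed vanishes. At such a wave,
the Jordan chain of the linearization acquires a third vector, which decays
ahead of the wave but not behind it. The pairing of this vector with the wave
is $\frac12(I_c')^2$, where $I_c$ is the integral of the wave of speed $c$.
They show that a small component along this vector makes the speed drift,
which gives instability without an unstable eigenvalue.

All solitary waves of (\ref{bo}) have the same momentum, so all of them are
critical, and one may try to follow the drift up to $c=\infty$. The role of
$I_c'$ is taken by a function of the transverse variable. Let
$\Lambda=1+y\cdot\nabla$ and $A_2=1+|D_2|$, and define
\begin{equation}\label{def-theta}
F(y_2)=\int_\R\Lambda Q(y_1,y_2)\,dy_1,
\qquad
\theta=\frac{\int_\R F\,A_2^{-1}F\,dy_2}{\int_\R F^2\,dy_2}.
\end{equation}
Since $\int F=-\int Q\ne0$, Plancherel's theorem shows that $0<\theta<1$.

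\begin{theorem}[Main Theorem]\label{main}
For every $k\ge0$ and $\epsilon>0$ there exist $T\in(0,\infty)$ and a solution
$u\in C^\infty([0,T),H^\infty)$ of {\rm(\ref{bo})} with
$\norm{u(0)-Q}_{H^k}<\epsilon$ which blows up at time $T$. More precisely,
\[
u(t,x)=\frac1{\lambda(t)}\bigl(Q+w(t)\bigr)
\Bigl(\frac{x-X(t)e_1}{\lambda(t)}\Bigr),
\]
where, as $t\nearrow T$,
\begin{enumerate}
\item[(i)] $(T-t)^{-1/(2-\theta)}\lambda(t)$ has a finite positive limit, and
$X(t)$ has a finite limit;
\item[(ii)] $\norm{w(t)}_{L^\infty}+\norm{|D|^{1/2}w(t)}_{H^m}\to0$ for every
$m\ge0$;
\item[(iii)] $u(t)-\lambda(t)^{-1}Q((\cdot-X(t)e_1)/\lambda(t))$ converges
strongly in $L^2$.
\end{enumerate}
In particular, $\norm{u(t)}_{L^\infty}$ and $\norm{|D|^{1/2}u(t)}_{L^2}^2$ are
asymptotic to positive multiples of $(T-t)^{-1/(2-\theta)}$.
\end{theorem}

\begin{remark}
Thus the threshold $\norm{Q}_{L^2}$ for the a priori bound is sharp, and the
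solitary waves are unstable by blow-up. The exponent $1/(2-\theta)$ lies
strictly between $1$ and the self-similar value $1/2$.
\end{remark}

\begin{remark}
The profile $P$ of Section~\ref{sect-jordan} and the formula (\ref{def-theta})
are the counterparts of those in \cite{CLY}; see also \cite{MMR} and the
formal theory in \cite{PG}. In \cite{CLY} the constant is found numerically to
be about $1.66$. Here $\theta<1$ is automatic, and it is the reason why the
collapse occurs at a finite point.
\end{remark}

\begin{remark}
We do not prove that this blow-up is stable, or that every solution with
negative energy blows up.
\end{remark}

\noindent{\it Method of proof and plan of the paper.}\quad
The third vector of the Jordan chain is built in Section~\ref{sect-jordan}.
In Section~\ref{sect-reduction} we follow the drift along it, together with
the radiation that it produces. This takes the place of the center manifold
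reduction of \cite{CCP}. The reduced system loses derivatives, so we insert a
smoothing operator of Nash -- Moser type. Our operator looks only into the
past, so that the system becomes a delay equation. Its solution satisfies
(\ref{bo}) up to an error vanishing to infinite order at the blow-up time. In
Section~\ref{sect-energy} we show that the linearized flow loses only a fixed
power of $\lambda$. This requires a correction to the energy. Corrections of
this kind were introduced in \cite{MP}; ours is a sum over all dyadic scales
of the radiation. In Sections~\ref{sect-nonlinear} and \ref{sect-data} we
remove the error by solving backward in time and passing to a limit, as in
\cite{Me90,Ma}. Three appendices contain auxiliary results.

\section{The Jordan chain at the zero eigenvalue}\label{sect-jordan}

From now on, functions on $\R^2$ are real and even in the second variable,
unless they are written as derivatives $\p^\alpha f$. We denote by
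$\ip{\cdot,\cdot}$ and $\norm{\cdot}$ the pairing and the norm of $L^2(\R^2)$,
and by $\eta$ the Fourier variable dual to $y$. Put
\[
\lambda=e^{-\tau},\qquad Z=\p_\tau+\Lambda,\qquad
f^\sharp(\tau,x)=\lambda^{-1}f(\tau,x/\lambda),
\]
so that $(Zf)^\sharp=\p_\tau f^\sharp$. We call $f(\tau,y)$ \emph{regular} if
$\tau\mapsto f^\sharp$ is smooth with values in $H^\infty$. One has
\[
Z\p_i=\p_i(Z-1),\qquad Z(fg)=gZf+f(Z-1)g,\qquad
\frac d{d\tau}\ip{f,g}=\ip{Zf,g}+\ip{f,Zg},
\]
and the commutator $[Z,m(\tau,D)]$ has the symbol
$(\p_\tau-\eta\cdot\nabla_\eta)m$.

By Lemma~\ref{lemma-decay}, $|\p^\alpha\Lambda^jQ|\lesssim\ip{y}^{-3}$ for all
$\alpha$ and $j$. Hence $Q$ is regular, and the Fourier transforms of
$\Lambda^jQ$ are continuous and rapidly decreasing. Differentiating the family
of solitary waves, we get
\begin{equation}\label{chain}
\cH\p_1Q=0,\qquad \cH\Lambda Q=-Q,\qquad \ip{\Lambda Q,Q}=0.
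\end{equation}
The last identity expresses the criticality of $Q$.

By Proposition~\ref{prop-fls}, $\tilde\cH=\cH+\ip{\cdot,\p_1Q}\p_1Q$ is an
isomorphism from $H^{k+1}$ to $H^k$ in our symmetry class. Its iterated
commutators with $Z$ are bounded between the same spaces. Therefore
$\tilde\cH^{-1}$ preserves regularity, and
\begin{equation}\label{inverse}
\norm{Z^j\tilde\cH^{-1}g}_{H^{k+1}}\lesssim\sum_{i\le j}\norm{Z^ig}_{H^k}.
\end{equation}

Write $A-A_2=B\p_1$. The symbol $(|\eta|-|\eta_2|)/(i\eta_1)$ of $B$ is
bounded, odd in $\eta_1$, and homogeneous of degree zero; in particular $B$
commutes with $Z$. Fix an even $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$,
abbreviate $\chi F=\chi(y_1)F(y_2)$, and set
\[
h=\frac12A_2^{-1}F,\qquad
R=-2h(y_2)\int_{y_1}^\infty\chi,\qquad
\Theta=\int_{-\infty}^{y_1}(\Lambda Q-\chi F)\,dy_1 .
\]
The last integrand is even in $y_1$ and has zero integral in $y_1$. So
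$\Theta$ is odd in $y_1$, and $|\p^\alpha\Lambda^j\Theta|\lesssim\ip{y}^{-2}$.
Also $(y_2\p_2)^jh\in H^\infty(\R)$ for all $j$, so that all
$\p^\alpha\Lambda^jR$ are bounded and $\p_1R=A_2^{-1}(\chi F)$ is regular.
We define
\begin{equation}\label{def-P}
V=\tilde\cH^{-1}\bigl(2QR-B\p_1R+\Theta\bigr),\qquad P=R+V.
\end{equation}
Then $V$ is regular and all $\p^\alpha\Lambda^jP$ are bounded.

\begin{proposition}\label{prop-P}
One has $A\p_1P-\p_1(2QP)=\Lambda Q$, and
\begin{equation}\label{P-identities}
\ip{P,Q}=\frac12\int_\R F^2>0,\qquad
\ip{\Lambda P,Q}-\ip{P^2,\p_1Q}=\theta\ip{P,Q}.
\end{equation}
\end{proposition}

\begin{proof}
Using $Q^2=AQ$ and $A\p_1R=\chi F+\p_1B\p_1R$, we compute
\[
\ip{2QR,\p_1Q}=-\ip{A\p_1R,Q}=-\ip{\chi F,Q}+\ip{B\p_1R,\p_1Q}.
\]
Hence $\ip{\tilde\cH V,\p_1Q}=-\ip{\Lambda Q,Q}=0$. It follows that
$\ip{V,\p_1Q}=0$ and
\begin{equation}\label{HV}
\cH V=2QR-B\p_1R+\Theta .
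\end{equation}
Applying $\p_1$, we obtain the equation for $P$.

Let the subscripts $e$ and $o$ denote the even and odd parts in $y_1$. Then
$R_e=-h$, while $B\p_1R$ and $\Theta$ are odd. So $P_e=V_e-h$, and (\ref{HV})
gives $\cH V_e=-2Qh$, that is, $AV_e=2QP_e$. By (\ref{chain}),
\[
\ip{P,Q}=-\ip{h,Q}-\ip{\cH V_e,\Lambda Q}
=\ip{h,2Q\Lambda Q-Q}=\ip{h,A\Lambda Q}.
\]
The function $A\Lambda Q$ is integrable, and its integral in $y_1$ is $A_2F$,
as one sees by restricting its Fourier transform to $\eta_1=0$. This proves
the first identity. Next,
\begin{align*}
-\ip{P^2,\p_1Q}&=\ip{2QP_e,\p_1P_o}+\ip{2QP_o,\p_1P_e}\\
&=\ip{V_e,A\p_1P_o-\p_1(2QP_o)}=\ip{V_e,\Lambda Q}.
\end{align*}
Adding $\ip{\Lambda P,Q}=-\ip{P_e,\Lambda Q}$, we get
$\ip{h,\Lambda Q}=\frac12\int FA_2^{-1}F=\theta\ip{P,Q}$.
\end{proof}

\section{Slow manifold reduction}\label{sect-reduction}

Given a smooth function $b(\tau)>0$, we change variables by
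\begin{equation}\label{change}
u(t,x)=\frac1\lambda U\Bigl(\tau,\frac{x-Xe_1}\lambda\Bigr),\qquad
\frac{dt}{d\tau}=\frac{\lambda^2}b,\qquad \frac{dX}{d\tau}=\frac\lambda b .
\end{equation}
Equation (\ref{bo}) becomes $\cE(U)=0$, where
\begin{equation}\label{def-E}
\cE(U)=bZU-\p_1(AU-U^2).
\end{equation}
We look for $U$ close to $Q+bP$ near the soliton. The identities
(\ref{P-identities}) will then force $b'\approx-\theta b$.

Fix $\delta=\frac1{10}\min(\theta,1-\theta)$ and an integer
$n\ge1/(10\delta)$. The construction starts at a large time $\tau_0$.
\emph{All constants below are independent of $\tau_0$.} Besides $H^k$, we use
the norms
\[
\norm f_{\cA^k}=\int\ip\eta^k|\hat f|\,d\eta,\qquad
\norm f_*^2=\ip{\cM f,f},\qquad
\cM=A-\Pi,\quad \Pi=\bigl(1+(D_1/b)^{2n}\bigr)^{-1}.
\]
Note that $H^{k+2}\subset\cA^k\subset W^{k,\infty}$,
$\cA^k\cdot\cA^k\subset\cA^k$, and $\cA^k\cdot H^k\subset H^k$. The symbol
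$\mu^2$ of $\cM$ satisfies
\begin{equation}\label{mu}
|\eta|\le\mu^2\le1+|\eta|,\qquad
\mu^2\asymp|\eta|+\min(1,|\eta_1|/b)^{2n}.
\end{equation}
By the Sobolev inequality,
$\norm f_{L^4}\lesssim\norm f_*\lesssim\norm f_{H^{1/2}}$. The norm
$\norm\cdot_*$ is designed to give little weight to the radiation emitted at
much earlier times.

A \emph{state} is a pair $\bx=(\beta,\rho)$ of a smooth function $\beta(\tau)$
and a regular function $\rho$, both vanishing for $\tau\le\tau_0$. We set
\[
b=\exp\Bigl(-\theta\tau+\int_{\tau_0}^\tau\beta\Bigr),\qquad
|\bx|_k=\sum_{j\le k}\Bigl(e^{\delta\tau}|\beta^{(j)}|
+e^{(\theta+2\delta)\tau}\norm{Z^j\rho}_{\cA^k}
+e^{-\delta\tau}\norm{Z^j\rho}_{H^k}\Bigr).
\]
In the next three lemmas we assume that, for some $\tau_1$, $K$, and $M$,
\begin{equation}\label{standing}
|\bx|_0\le1,\qquad|\bx|_K\le M\qquad\text{for }\tau\le\tau_1.
\end{equation}
If $\tau_0$ is large, this implies on $[\tau_0,\tau_1]$, with
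$\ell=\lambda/b$, that
\begin{equation}\label{b-bounds}
\tfrac12\le be^{\theta\tau}\le2,\qquad b\le1,\qquad
b^{1/2}\lesssim e^{-5\delta\tau},\qquad \ell'/\ell\le-5\delta .
\end{equation}
We write $f=O_H(a)$ if $\norm{Z^jf}_{H^k}\le C(K,M)\,a(\tau)$ on
$[\tau_0,\tau_1]$ for all $j,k\le K-d$. The symbols $O_\cA$ and $O_*$ refer in
the same way to $\norm{Z^jf}_{\cA^k}$ and $\norm{\ip D^kZ^jf}_*$. The loss $d$
is an integer that depends only on $\theta$, and \emph{not on $K$}. We
increase it finitely many times.

\begin{lemma}\label{lemma-free}
Let $g$ be regular and vanish for $\tau\le\tau_0$. Let $f$ be the solution of
\[
bZf-\p_1Af=bg\qquad\text{or of}\qquad bZf-\p_1A_2f=bg
\]
that vanishes for $\tau\le\tau_0$. Let $j\le k\le K-n-1$, and put
$\cJ=\ip{D_1/b}^{-1}$ and $[g]_Y=\sum_{i\le k+n+1}\norm{\cJ Z^ig}_Y$. Then $f$
is regular, and
\begin{align*}
\norm{Z^jf}_{\cA^k}&\lesssim[g]_{\cA^k}
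+\int_{\tau_0}^\tau e^{-(\tau-\sigma)}[g]_{\cA^k}(\sigma)\,d\sigma,\\
\norm{Z^jf}_{H^k}&\lesssim[g]_{H^k}
+\int_{\tau_0}^\tau e^{-5\delta\min(j,1)(\tau-\sigma)}[g]_{H^k}(\sigma)\,d\sigma,\\
\norm{\ip D^kZ^jf}_*&\lesssim[g]_{H^{k+1}}
+\int_{\tau_0}^\tau e^{-(\tau-\sigma)/2}[g]_{H^{k+1}}(\sigma)\,d\sigma .
\end{align*}
\end{lemma}

\begin{proof}
Let $z_0$ and $g_0$ be the Fourier transforms of $f^\sharp$ and $g^\sharp$ at
the frequency $\xi$. Then
\[
z_0'=i\omega z_0+g_0,\qquad \omega=\ell\xi_1(1+\lambda|\xi|),
\]
with $|\xi_2|$ in place of $|\xi|$ for the second equation. Regularity of $f$
follows from Duhamel's formula. The function $a=\omega'/\omega$ satisfies
$a\le-5\delta$, and it is bounded together with $K$ derivatives, uniformly in
$\xi$. Define
\[
z_{j+1}=z_j'-jaz_j,\qquad g_{j+1}=g_j'-(j+1)ag_j .
\]
By induction,
\begin{equation}\label{zj}
z_{j+1}=i\omega z_j+g_j,\qquad\text{that is,}\qquad z_j'=(i\omega+ja)z_j+g_j .
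\end{equation}
The function $z_j-g_j/(1-i\omega)$ solves the last equation with $g_j$
replaced by $(1+ja-\p_\tau)\bigl(g_j/(1-i\omega)\bigr)$. Consequently,
\[
|z_j(\tau)|\lesssim q_j(\tau)
+\int_{\tau_0}^\tau e^{-5\delta j(\tau-\sigma)}q_{j+1}(\sigma)\,d\sigma,
\qquad q_j=\ip\omega^{-1}\sum_{i\le j}|\p_\tau^ig_0| .
\]
For $j\ge1$, $\p_\tau^jz_0$ is a combination of $z_1,\dots,z_j$ with bounded
coefficients. We have $\eta=\lambda\xi$, $|\omega|\ge|\eta_1|/b$, and
$\ip{\lambda(\tau)\xi}\le\ip{\lambda(\sigma)\xi}$ for $\sigma\le\tau$.
Moreover, $\norm f=\norm{f^\sharp}$ and
$\norm f_{\cA^0}=\lambda\norm{f^\sharp}_{\cA^0}$. Taking weighted $L^1$ and
$L^2$ norms in $\xi$, we get the first two estimates.

For the third one we use $\mu\lesssim|\eta|^{1/2}+\min(1,|\omega|)^n$. The
first term equals $e^{-(\tau-\sigma)/2}|\lambda(\sigma)\xi|^{1/2}$. For the
second term, $n$ applications of (\ref{zj}) give
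$\min(1,|\omega|)^n|z_j|\lesssim|z_{j+n}|+q_{j+n}$, and $5\delta n\ge1/2$.
\end{proof}

In particular, if $\norm{\cJ Z^jg}_{H^k}\lesssim b^{1/2}$ for $j,k\le K-d$,
then, since $\theta<1$,
\begin{equation}\label{radiation}
f=O_H(e^{-4\delta\tau_0}),\qquad Zf=O_H(e^{-4\delta\tau}),\qquad
f=O_*(b^{1/2}).
\end{equation}

The function $bR$ is not in $L^2$. We replace it by the shelf that the wave
actually leaves behind. Let $\zeta(\tau)=\zeta_0(\tau-\tau_0)$, where
$\zeta_0$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Define $r$ by
\begin{equation}\label{def-r}
bZr-\p_1A_2r=-\zeta b\chi F,\qquad r=0\ \text{ for }\tau\le\tau_0,
\end{equation}
and put $\tilde r=r-\zeta bR$.

\begin{lemma}\label{lemma-shelf}
The function $r$ satisfies {\rm(\ref{radiation})}, $r=O_\cA(b\tau)$, and
$\norm{\nabla r}_{L^\infty}\lesssim b$. Moreover,
\begin{equation}\label{r-tilde}
\p_1\tilde r=O_H(be^{-4\delta\tau}),\qquad
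|\p^\alpha Z^j\tilde r|\lesssim be^{-2\delta\tau}\ip y^{1/4}
\quad\text{for }|\alpha|,j\le K-d.
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transforms of $Z^j(\zeta\chi F)$ are bounded and rapidly
decreasing. Hence $\cJ Z^j(\zeta\chi F)$ has norm $O(b^{1/2})$ in $H^k$ and
$O(b\log(2/b))=O(b\tau)$ in $\cA^k$. Lemma~\ref{lemma-free} gives
(\ref{radiation}) and $r=O_\cA(b\tau)$.

After the Fourier transform in $x_2$, (\ref{def-r}) is a transport equation,
and the transform of $r^\sharp$ equals
\begin{equation}\label{transport}
-\int_{\tau_0}^\tau\zeta(\sigma)\,
\chi\Bigl(\frac{x_1+s(\sigma)}{\lambda(\sigma)}\Bigr)
\hat F(\lambda(\sigma)\xi_2)\,d\sigma,\qquad
s(\sigma)=\int_\sigma^\tau\ell\,(1+\lambda|\xi_2|).
\end{equation}
Since $\ell\ge\lambda$, we have $s(\sigma)\ge\lambda(\sigma)-\lambda(\tau)$.
So $r$, like $R$, vanishes for $y_1\ge1$. By (\ref{def-r}),
\[
\p_1\tilde r=bA_2^{-1}Zr,
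\]
which is $O_H(be^{-4\delta\tau})$ and $O_\cA(b^2\tau)$. Integrating from
$y_1=1$, and also using $r=O_\cA(b\tau)$, we find
\[
|\p^\alpha Z^j\tilde r|\lesssim\min(b\tau,\,b^2\tau\ip y)
\le b^{5/4}\tau\ip y^{1/4}.
\]
This proves (\ref{r-tilde}), and hence $|\p_1r|\lesssim b$.

To bound $\p_2r$, split the integral (\ref{transport}) into unit intervals
ending at $\sigma_i=\tau-i$, $i\ge0$. Since $|s'|\ge\ell$, the integrand is
supported on a subset of measure $O(\lambda/\ell)=O(b(\sigma_i))$ of the
$i$th interval. Therefore
\[
|\p_2r|\lesssim\lambda^2\sum_ib(\sigma_i)
\int|\xi_2|\ip{\lambda(\sigma_i)\xi_2}^{-3}d\xi_2
\lesssim\sum_ie^{-2i}b(\sigma_i)\lesssim b .\qedhere
\]
\end{proof}

We now define a new state $\Phi(\bx)=(\tilde\beta,\tilde\rho)$. Let
\begin{equation}\label{def-v}
v=\tilde\cH^{-1}\bigl(2Q(r+\rho)-B\p_1r+\zeta b\Theta\bigr),\qquad
W=r+\rho+v,\qquad \tilde W=W-\zeta bP,
\end{equation}
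and let $\tilde\rho$ and $\tilde\beta$ be given by
\begin{gather}
bZ\tilde\rho-\p_1A\tilde\rho=-bZv-\p_1(W^2),\qquad
\tilde\rho=0\ \text{ for }\tau\le\tau_0,\label{def-rho}\\
b^2\ip{P,Q}\tilde\beta
=-b\ip{Z\tilde W,Q}+\ip{(2\zeta bP+\tilde W)\tilde W,\p_1Q}.\label{def-beta}
\end{gather}
The restriction of $\Phi(\bx)$ to $(-\infty,\tau]$ depends only on the
restriction of $\bx$ to the same half-line.

\begin{lemma}\label{lemma-gain}
One has $v=O_H(b)$, the function $\tilde\rho$ satisfies
{\rm(\ref{radiation})}, and
\begin{equation}\label{gain}
|\Phi(\bx)|_{K-d}\le C(K,M)\,e^{-\delta\tau}\qquad\text{for }\tau\le\tau_1 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{standing}), $\rho=O_\cA(be^{-2\delta\tau})$ and
$\rho=O_H(e^{\delta\tau})$. From (\ref{inverse}), (\ref{def-P}), and
(\ref{r-tilde}),
\[
v-\zeta bV=\tilde\cH^{-1}\bigl(2Q(\tilde r+\rho)-B\p_1\tilde r\bigr)
=O_H(be^{-2\delta\tau}).
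\]
Hence $v=O_H(b)$, and $\tilde W=\tilde r+\rho+(v-\zeta bV)$ obeys the
pointwise bound in (\ref{r-tilde}). As $\ip y^{1/2}\ip y^{-3}$ is integrable,
(\ref{def-beta}) gives $|\tilde\beta^{(j)}|\lesssim e^{-2\delta\tau}$ for
$j\le K-d$.

Next, $W=O_\cA(b\tau)$ and $W=O_H(e^{\delta\tau})$. So $W^2=O_\cA(b^{3/2})$
and $W^2=O_H(b^{1/2})$. The symbol of $\cJ b^{-1}\p_1$ is bounded, and the
Cauchy -- Schwarz inequality gives
$\norm{\cJ f}_{\cA^k}\lesssim b^{1/2}\norm f_{H^{k+1}}$. Thus the source
$g=-Zv-b^{-1}\p_1(W^2)$ in (\ref{def-rho}) satisfies
\[
\norm{\cJ Z^jg}_{\cA^k}\lesssim b^{3/2}\lesssim e^{-(\theta+5\delta)\tau},
\qquad\norm{\cJ Z^jg}_{H^k}\lesssim b^{1/2}.
\]
Since $\theta+5\delta<1$, Lemma~\ref{lemma-free} yields
$\tilde\rho=O_\cA(e^{-(\theta+5\delta)\tau})$, as well as (\ref{radiation}).
These bounds imply (\ref{gain}).
\end{proof}

We call $f$ \emph{flat} if $\norm{Z^jf}_{H^k}\le C_{j,k,N}e^{-N\tau}$ for all
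$j$, $k$, $N$, and likewise for functions of $\tau$ alone.

\begin{proposition}\label{prop-approx}
Let $\tau_0$ be large and $\tau_\star=\tau_0+1$. On $[\tau_\star,\infty)$
there exist a smooth $b>0$ and a regular $U=Q+W$ such that:
\begin{enumerate}
\item[(i)] $be^{\theta\tau}$ lies in $[\frac12,2]$ and converges as
$\tau\to\infty$, and $b'/b$ is bounded with all its derivatives;
\item[(ii)] for all $j$ and $k$,
\begin{gather}
\norm{Z^jW}_{H^k}\lesssim e^{-4\delta\tau_0},\qquad
\norm{ZW}\lesssim e^{-4\delta\tau},\label{W1}\\
\norm{\ip D^kZ^jW}_*\lesssim b^{1/2},\qquad
\norm{\nabla W}_{L^\infty}\lesssim b;\label{W2}
\end{gather}
\item[(iii)] $\cE(U)$ is flat.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $d$ as in Lemma~\ref{lemma-gain}, and let $\mathscr S$ be the smoothing
operator of Lemma~\ref{lemma-smoothing} with $\kappa=\delta/(4d+4)$. We solve
\begin{equation}\label{delay}
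\bx=\mathscr S\Phi(\bx)
\end{equation}
step by step. Let $s_0=\tau_0$ and $s_{i+1}-e^{-\kappa s_{i+1}}=s_i$; then
$s_i\nearrow\infty$. The zero state solves (\ref{delay}) up to $s_0$. Suppose
that $\bx$ solves it up to $s_i$, with $|\bx|_d\le1$. Then the right-hand side
of (\ref{delay}) is defined up to $s_{i+1}$, and it extends $\bx$ as a
solution. By (\ref{gain}) and Lemma~\ref{lemma-smoothing}, the extension
satisfies
\[
|\bx|_d\le Ce^{(2d\kappa-\delta)\tau}\le Ce^{-\delta\tau_0/2}\le1 .
\]
Thus $\bx$ exists on $\R$. If $|\bx|_K$ is bounded for some $K\ge d$, the same
two lemmas give $|\bx|_{K+1}\lesssim e^{(2(d+1)\kappa-\delta)\tau}\le1$ for
$\tau\ge\tau_0$. So (\ref{standing}) holds for every $K$, with $M$ independent
of $\tau_0$ and $\tau_1$. By the last part of Lemma~\ref{lemma-smoothing},
$\beta-\tilde\beta$ and $\rho-\tilde\rho$ are flat. Statement (i) is now
clear. Statement (ii) follows from
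$W=r+v+\tilde\rho+(\rho-\tilde\rho)$, Lemmas~\ref{lemma-shelf} and
\ref{lemma-gain}, and $\norm\rho_{\cA^1}\lesssim b$.

For $\tau\ge\tau_\star$ we have $\zeta=1$ and
\[
\cE(U)=b\Lambda Q+bZW-\p_1(\cH W-W^2).
\]
Insert (\ref{def-r}), (\ref{def-v}), and (\ref{def-rho}), and use
$A=A_2+B\p_1$ and $\p_1\Theta=\Lambda Q-\chi F$. The result is
\begin{equation}\label{E-formula}
\cE(U)=\ip{v,\p_1Q}\,\p_1^2Q+(bZ-\p_1A)(\rho-\tilde\rho).
\end{equation}
On the other hand, by (\ref{chain}), (\ref{P-identities}), and
(\ref{def-beta}),
\[
\ip{\cE(U),Q}=b\ip{ZW,Q}-\ip{W^2,\p_1Q}
=b^2\ip{P,Q}\Bigl(\frac{b'}b+\theta-\tilde\beta\Bigr)
=b^2\ip{P,Q}(\beta-\tilde\beta).
\]
Pairing (\ref{E-formula}) with $Q$, we see that $\ip{v,\p_1Q}$ is flat. Hence
so is $\cE(U)$.
\end{proof}

\section{Energy and smoothing estimates}\label{sect-energy}

Let $U$ be as in Proposition~\ref{prop-approx}. We write
\[
\cE=\cE(U),\quad \cH_U=A-2U,\quad \Psi=ZU,\quad S=AU-U^2,\quad E'=S-U .
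\]
Here $E'$ is the gradient of the energy at $U$. Direct computation gives
\begin{equation}\label{S}
\cH_U\p_1U=\p_1S=b\Psi-\cE,\qquad ZS=\cH_U\Psi-E'.
\end{equation}
Applying $\p_1$ and $Z$ to $b\Psi=\p_1S+\cE$, we obtain the time-dependent
version of the Jordan chain:
\begin{equation}\label{modes}
\begin{aligned}
(bZ-\p_1\cH_U)\p_1U&=-b\,\p_1U+\p_1\cE,\\
(bZ-\p_1\cH_U)\Psi&=\p_1U-(2b+b')\Psi+(Z+2)\cE .
\end{aligned}
\end{equation}

Let $\eps$ be a regular solution of the linear equation
\begin{equation}\label{linear}
bZ\eps=\p_1\cH_U\eps+g
\end{equation}
on an interval $[\tau_2,\tau_1]\subset[\tau_\star,\infty)$. By (\ref{W1}),
$\p_1U$ and $\Psi$ are close to the mutually orthogonal functions $\p_1Q$ and
$\Lambda Q$. So there is a unique decomposition
\begin{equation}\label{decomp}
\eps=f+c_1\p_1U+c_2\Psi,\qquad\ip{f,\p_1Q}=\ip{f,\Lambda Q}=0,
\end{equation}
and $|c_1|+|c_2|\lesssim\norm\eps$. By (\ref{modes}),
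\begin{equation}\label{f-eq}
bZf=\p_1\cH_Uf-m_1\p_1U-m_2\Psi+\tilde g,
\end{equation}
where $\tilde g=g-c_1\p_1\cE-c_2(Z+2)\cE$ and
\begin{equation}\label{def-m}
m_1=b(c_1'-c_1)+c_2,\qquad m_2=bc_2'-(2b+b')c_2 .
\end{equation}
Differentiating the constraints in (\ref{decomp}), we get for
$\psi\in\{\p_1Q,\Lambda Q\}$
\[
m_1\ip{\p_1U,\psi}+m_2\ip{\Psi,\psi}
=\ip{f,b\Lambda\psi-\cH_U\p_1\psi}+\ip{\tilde g,\psi}.
\]
Here $A\p_1\psi\in\dot H^{-1/2}$, while $\Lambda\psi$ and $U\p_1\psi$ are
bounded in $L^{4/3}$. Hence
\begin{equation}\label{m-bound}
|m_1|+|m_2|\lesssim\norm f_*+\norm{\tilde g}.
\end{equation}
We introduce the form $\cL$ and the first variation $\nu$ of the energy:
\[
\cL(f_1,f_2)=\ip{(\cH_U-\Pi)f_1,f_2},\qquad\cL(f)=\cL(f,f),\qquad
\nu=\ip{f,E'}.
\]
Since $U$ is bounded in $L^2$, one has
$|\cL(f_1,f_2)|\lesssim\norm{f_1}_*\norm{f_2}_*$. We will also use the
following consequence of (\ref{W1}), (\ref{W2}), and H\"older's inequality:
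\begin{equation}\label{product}
\norm{Z^j\bigl((2Q+W)W\bigr)}_{W^{1,4/3}}\lesssim b^{1/2}.
\end{equation}

\begin{lemma}\label{lemma-coercive}
There are $c_0,C>0$ such that $\cL(f)\ge2c_0\norm f_*^2-C\nu^2$ for all large
$\tau_0$.
\end{lemma}

\begin{proof}
Since $E'=-Q+|D|W-(2Q+W)W$, we have $\ip{f,Q}=-\nu+O(b^{1/2})\norm f_*$. Write
$f=f_1+f_2$, where $\hat f_2$ is the restriction of $\hat f$ to
$|\eta_1|\le b^{1/2}$. Then $\norm f_*^2=\norm{f_1}_*^2+\norm{f_2}_*^2$, and
$\Pi\le b^n$ on the support of $\hat f_1$. By the Hausdorff -- Young and
H\"older inequalities,
\[
\norm{f_2}_{L^6}\lesssim
\bigl\Vert|\eta|^{-1/2}\bigr\Vert_{L^3(|\eta_1|\le b^{1/2})}\norm f_*
\lesssim b^{1/12}\norm f_* .
\]
Also $|\int Wf^2|\lesssim\norm W\norm f_*^2$. So, with $o(1)\to0$ as
$\tau_0\to\infty$,
\[
\cL(f)=\ip{\cH f_1,f_1}+\norm{f_2}_*^2+o(1)\norm f_*^2,
\]
and the pairings of $f_1$ with $Q$, $\Lambda Q$, $\p_1Q$ are at most
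$|\nu|+o(1)\norm f_*$ in modulus. It remains to apply
Lemma~\ref{lemma-weinstein} to $f_1$.
\end{proof}

The derivative of $\cL(f)$ contains one term that is too large. It comes from
\begin{equation}\label{def-G}
\cL(\Psi,f)=\ip{G,f}+\nu,\qquad G=ZS-\Pi\Psi;
\end{equation}
see (\ref{S}). To measure $G$ we use the norms
\[
\norm Y_\dagger=\norm{\cM^{-1/2}AY},\qquad
\tn Y=\norm Y_\dagger+\norm{ZY}_\dagger .
\]
Both $|\ip{Y,f}|$ and $|\ip{AY,f}|$ are at most $\norm Y_\dagger\norm f_*$,
and $\norm Y\le\norm Y_\dagger\lesssim\norm Y_{W^{1,4/3}}$.

\begin{lemma}\label{lemma-G}
For $i=0,1$ and $s\ge b$,
\[
\norm{Z^iG}_\dagger\lesssim b^{1/2},\qquad
\norm{\mathbf 1_{|D_1|\ge s}Z^iG}_\dagger\lesssim bs^{-1/2}.
\]
\end{lemma}

\begin{proof}
By (\ref{S}), $\p_1Z^jS=(Z+1)^j(b\Psi-\cE)$. For $|\eta_1|\ge b$ we have
$\mu\gtrsim1$, and the symbols of $\Pi$ and $[Z,\Pi]$ are $O(b/|\eta_1|)$. In
this region, therefore,
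\[
|\widehat{Z^iG}|\lesssim\frac b{|\eta_1|}\sum_{j\le3}
\Bigl(|\widehat{\Lambda^jQ}|+|\widehat{Z^jW}|+b^{-1}|\widehat{Z^j\cE}|\Bigr).
\]
On $|\eta_1|\ge s$, the first term contributes $O(bs^{-1/2})$ to the norm. By
(\ref{W2}), the other two contribute $O(b^{3/2}s^{-1})$. This proves the
second bound.

For $|\eta_1|\le b$ we use $S=AW-(2Q+W)W$, which gives
\[
G=\cM ZW-|D|W-Z\bigl((2Q+W)W\bigr)-\Pi\Lambda Q .
\]
The symbol of $[Z,\cM]$ is $O(\mu^2)$. So the first three terms are
$O(b^{1/2})$ in the norm $\tn\cdot$, by (\ref{W2}) and (\ref{product}). For
the last term it suffices to note that, by (\ref{mu}),
\[
\int_{|\eta_1|\le b}\mu^{-2}\ip{\eta_2}^{-2}\,d\eta
\lesssim\int_0^b\log\frac{2b}{\eta_1}\,d\eta_1\lesssim b.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma-correction}
For large $\tau_0$ there is a quadratic form $\mathcal C$, depending on
$\tau$, such that $|\mathcal C(f)|\le c_0\norm f_*^2$ and
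\[
\frac d{d\tau}\mathcal C(f)=-\frac{2m_2}b\ip{G,f}
+O\bigl(\norm f_*^2+b^{-2}\norm{\tilde g}^2\bigr).
\]
\end{lemma}

\begin{proof}
Since $\int\Lambda Q\ne0$, there is $\eta_0>0$ such that
$|\widehat{\Lambda Q}|\gtrsim1$ for $|\eta|\le20\eta_0$. This allows us to
read off $m_2$ from each dyadic range of small frequencies $\eta_1$
separately.

Let $\varphi\in C_c^\infty(-2,2)$ be even, equal to $1$ on $[-1,1]$, and
nonincreasing on $\R_+$. Put
$\Delta_j=\varphi(D_1/2^jb)-\varphi(D_1/2^{j-1}b)$. We will fix a large $j_0$,
and then take $\tau_0$ so large that $2^{j_0}b\le\eta_0$. Define
\[
G^\flat=\varphi(D_1/\eta_0)G,\qquad G_{j_0}=\varphi(D_1/2^{j_0}b)G^\flat,
\qquad G_j=\Delta_jG^\flat\quad(j>j_0).
\]
Then $G^\flat=\sum_{j\ge j_0}G_j$, and $G_j=0$ when $2^jb\ge4\eta_0$. By
Lemma~\ref{lemma-G},
\begin{equation}\label{Gj}
\norm{G-G^\flat}_\dagger\lesssim b,\qquad\tn{G_{j_0}}\lesssim b^{1/2},\qquad
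\tn{G_j}\lesssim2^{-j/2}b^{1/2}\quad(j>j_0),
\end{equation}
with constants independent of $j_0$.

Let $j\ge j_0$ and $2^jb\le8\eta_0$. Then
$\ip{\Delta_j\Lambda Q,\Lambda Q}\asymp2^jb$ and
$\tn{\Delta_j\Lambda Q}\lesssim(2^jb)^{1/2}$. By (\ref{W2}),
\[
|\ip{\Delta_j\Lambda Q,ZW}|\lesssim2^{j/2}b,\qquad
\norm{\mathbf 1_{|D_1|\le2^{j+1}b}Z^i\Psi}_*\lesssim(2^jb)^{1/2}
\quad(i=0,1).
\]
For large $j_0$ we thus have $\ip{\Delta_j\Lambda Q,\Psi}\asymp2^jb$, and the
derivative of this quantity is $O(2^jb)$. Set
$Y_j=\Delta_j\Lambda Q/\ip{\Delta_j\Lambda Q,\Psi}$ and
$\gamma_j=\ip{G_j,\Psi}$. Then
\begin{equation}\label{Yj}
\ip{Y_j,\Psi}=1,\qquad\tn{Y_j}\lesssim(2^jb)^{-1/2},\qquad
|\gamma_j|+|\gamma_j'|\lesssim(2^jb)^{1/2}\tn{G_j}.
\end{equation}
We define
\[
\mathcal C(f)=\sum_{j\ge j_0}\bigl(2J_jK_j-\gamma_jJ_j^2\bigr),\qquad
J_j=\ip{Y_j,f},\quad K_j=\ip{G_j,f},
\]
where the terms with $2^jb\ge4\eta_0$ are zero. By (\ref{Gj}) and (\ref{Yj}),
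$|\mathcal C(f)|\lesssim2^{-j_0/2}\norm f_*^2$. We fix $j_0$ so that the first
claim holds. From now on constants may depend on $j_0$.

The Fourier transforms of $Y_j$, $G_j$, $ZY_j$, and $ZG_j$ are supported in
$\Omega_j=\{2^{j-1}b\le|\eta_1|\le2^{j+1}b\}$, where the lower bound is
omitted for $j=j_0$. Write (\ref{f-eq}) as
\[
bZf=\p_1(Af-\Gamma)-m_2\Psi+\tilde g,\qquad\Gamma=2Uf+m_1U,
\]
and let
$a_j^2=\int_{\Omega_j}\bigl(\mu^2|\hat f|^2+|\hat\Gamma|^2
+b^{-2}|\hat{\tilde g}|^2\bigr)d\eta$. The sets $\Omega_j$ have bounded
overlap, and $\norm{Uf}\le\norm U_{L^4}\norm f_{L^4}$. With (\ref{m-bound}),
this gives
\[
\sum_ja_j^2\lesssim\norm f_*^2+b^{-2}\norm{\tilde g}^2 .
\]
Since $|\eta_1|/b\le2^{j+1}$ on $\Omega_j$, we have
\begin{align*}
|J_j|&\lesssim\tn{Y_j}a_j,&
J_j'&=-m_2/b+O(2^j\tn{Y_j}a_j),\\
|K_j|&\lesssim\tn{G_j}a_j,&
K_j'&=-\gamma_jm_2/b+O(2^j\tn{G_j}a_j).
\end{align*}
In the derivative of the $j$th term of $\mathcal C$, the two multiples of
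$\gamma_jJ_jm_2/b$ cancel. What remains is
\[
-\frac{2m_2}bK_j+O\bigl(2^j(2^jb)^{-1/2}\tn{G_j}a_j^2\bigr)
=-\frac{2m_2}bK_j+O(a_j^2).
\]
We sum over $j$. Finally, (\ref{m-bound}) and the first bound in (\ref{Gj})
allow us to replace $G^\flat$ by $G$.
\end{proof}

\begin{proposition}\label{prop-linear}
There is $N_0$ such that the following holds for large $\tau_0$. Let
$N\ge N_0$, and let $\eps$ be a regular solution of {\rm(\ref{linear})} on
$[\tau_2,\tau_1]$ with $\eps(\tau_1)=0$, $\norm\eps_{H^1}\le1$, and
$\norm g_{H^1}\le Me^{-N\tau}$. Then
\[
\norm\eps\le C(M,N)\,e^{-(N-5)\tau}\qquad\text{on }[\tau_2,\tau_1].
\]
\end{proposition}

\begin{proof}
The quantities $f$, $c_1$, $c_2$, $\nu$ vanish at $\tau_1$. We have
$\norm f_{H^1}+|m_2|\lesssim1$, $\norm{\tilde g}_{H^1}\lesssim e^{-N\tau}$,
and $b^{-1}\lesssim e^\tau$.

We first bound $\nu$. From (\ref{S}) and $\ip{\p_1U,E'}=0$ we get
\[
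\cH_U\p_1E'=(\cH_U-1)(b\Psi-\cE),\quad(Z+1)E'=(\cH_U-1)\Psi,\quad
b\ip{\Psi,E'}=\ip{\cE,E'}.
\]
Hence (\ref{f-eq}) gives
\[
b(\nu'+\nu)=\ip{f,(\cH_U-1)\cE}+\ip{\tilde g-b^{-1}m_2\cE,E'}=O(e^{-N\tau}),
\]
and so $|\nu|\lesssim e^{-(N-1)\tau}$.

Next we differentiate $\cL(f)$:
\[
\frac d{d\tau}\cL(f)=2\cL(Zf,f)+\ip{[Z,\cM]f,f}-2\int(\Psi-U)f^2
=2\cL(Zf,f)+O(\norm f_*^2).
\]
We insert the four terms of (\ref{f-eq}). The symbol of $\p_1\Pi$ is $O(b)$,
so that
\[
|\cL(\p_1\cH_Uf,f)|=2|\ip{\p_1\Pi f,Uf}|
\le2\norm{\p_1\Pi f}_{L^4}\norm U\norm f_{L^4}\lesssim b\norm f_*^2 .
\]
For the second term, $\cL(\p_1U,f)=\ip{\p_1(S-\Pi U),f}$. On $|\eta_1|\le b$
we use that $S-\Pi U=\cM U-U^2$ is bounded in $\norm\cdot_\dagger$. On
$|\eta_1|\ge b$ we use that $\p_1(S-\Pi U)=b\Psi-\cE-\p_1\Pi U$ is $O(b)$ in
$L^2$. Thus $|\cL(\p_1U,f)|\lesssim b\norm f_*$. The third term is given by
(\ref{def-G}), and the fourth is $O(\norm{\tilde g}_{H^1}\norm f_*)$. By
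(\ref{m-bound}) and Lemmas~\ref{lemma-coercive} and \ref{lemma-correction},
the function $\mathcal F=\cL(f)-\mathcal C(f)$ satisfies
\[
\mathcal F\ge c_0\norm f_*^2-C\nu^2,\qquad
|\mathcal F'|\le C\norm f_*^2+Cb^{-2}\bigl(\nu^2+\norm{\tilde g}_{H^1}^2\bigr),
\]
with $C$ independent of $M$ and $N$. Therefore
\[
-\mathcal F'\le C_0\mathcal F+C(M,N)e^{-2(N-2)\tau},
\]
with $C_0$ independent of $M$ and $N$. If $2(N_0-2)>C_0$, integration from
$\tau_1$ gives $\norm f_*\lesssim e^{-(N-2)\tau}$.

By (\ref{m-bound}), the same bound holds for $m_1$ and $m_2$. For large $N_0$,
integrating (\ref{def-m}) from $\tau_1$ gives first
$|c_2|\lesssim e^{-(N-3)\tau}$ and then $|c_1|\lesssim e^{-(N-4)\tau}$. So
$\norm\eps_{L^4}\lesssim e^{-(N-4)\tau}$. Finally, by (\ref{linear}),
\[
b\Bigl|\frac d{d\tau}\norm\eps^2\Bigr|
=2\Bigl|\ip{g,\eps}-\int\p_1U\,\eps^2\Bigr|
\lesssim\bigl(\norm g+\norm\eps_{L^4}\bigr)\norm\eps,
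\]
and one more integration completes the proof.
\end{proof}

The function $U+\eps$ solves $\cE(U+\eps)=0$ exactly when
\begin{equation}\label{nonlinear}
bZ\eps=\p_1\cH_U\eps-\p_1(\eps^2)-\cE .
\end{equation}
The plain energy method would let the higher norms of $\eps$ grow at the rate
$1/b$. We avoid this by a local smoothing estimate of Kato's type \cite{Ka}.
Let $\phi=\pi-\arctan y_1$ and $\varpi=\ip{y_1}^{-1}$, so that
$\phi'=-\varpi^2$, and put
\[
\mathcal N_k=\sum_{|\alpha|\le k}\int\phi\,(\p^\alpha\eps)^2
\asymp\norm\eps_{H^k}^2 .
\]

\begin{lemma}\label{lemma-high}
If $\eps$ is a regular solution of {\rm(\ref{nonlinear})} with
$\norm\eps_{H^3}\le b$, then for $k\ge3$
\[
-\mathcal N_k'\le C_k\bigl(\mathcal N_k+b^{-2k}\norm\eps^2
+b^{-2}\norm\cE_{H^k}^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $\eps_\alpha=\p^\alpha\eps$. Since $Z\p^\alpha=\p^\alpha(Z-|\alpha|)$ and
$y_1\phi'$ is bounded,
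\[
b\mathcal N_k'=2\sum_{|\alpha|\le k}
\ip{\phi\eps_\alpha,\p^\alpha\p_1(A\eps-2U\eps-\eps^2)-\p^\alpha\cE}
+O(b\mathcal N_k).
\]
By Lemma~\ref{lemma-commutator},
\begin{equation}\label{positive}
2\ip{\phi\eps_\alpha,\p_1A\eps_\alpha}\ge
\norm{|D|^{1/2}(\varpi\eps_\alpha)}^2-C\norm\eps_{H^k}\norm\eps_{H^{k-1}} .
\end{equation}
In the terms with $U\eps$ and $\eps^2$ we apply the Leibniz rule, and
integrate by parts when all derivatives fall on one factor $\eps$. The cubic
term is $O(\norm\eps_{W^{1,\infty}}\mathcal N_k)=O(b\mathcal N_k)$ by the
usual Gagliardo -- Nirenberg estimate. By (\ref{W2}),
$|\nabla U|+|\phi'U|\lesssim\varpi^2+b$. So the terms with $U\eps$ are at most
\[
C\sum_{|\alpha|\le k}\norm{\varpi\eps_\alpha}^2+Cb\mathcal N_k
+C\norm\eps_{H^k}\norm\eps_{H^{k-1}} .
\]
The sum is absorbed by (\ref{positive}), because
\[
C\norm{\varpi\eps_\alpha}^2\le\norm{|D|^{1/2}(\varpi\eps_\alpha)}^2
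+C'\norm{\varpi\eps_\alpha}_{H^{-1/2}}^2
\]
and the last term is $O(\norm\eps_{H^k}\norm\eps_{H^{k-1}})$. Thus
\[
-b\mathcal N_k'\lesssim b\mathcal N_k
+\mathcal N_k^{1/2}\bigl(\norm\eps_{H^{k-1}}+\norm\cE_{H^k}\bigr).
\]
It remains to use
$\norm\eps_{H^{k-1}}\lesssim b\norm\eps_{H^k}+b^{1-k}\norm\eps$.
\end{proof}

\section{Nonlinear estimates}\label{sect-nonlinear}

Proposition~\ref{prop-linear} and Lemma~\ref{lemma-high} lose a fixed power
of $e^\tau$, while the nonlinearity doubles the rate of decay. This closes the
estimates.

\begin{proposition}\label{prop-nonlinear}
Let $\tau_0$ be large and $\tau_1>\tau_\star$. The solution of
{\rm(\ref{nonlinear})} with $\eps(\tau_1)=0$ exists on $[\tau_\star,\tau_1]$
and satisfies
\begin{equation}\label{uniform}
\norm{\eps(\tau)}_{H^k}\le C_{k,N}e^{-N\tau}\qquad\text{for all }k,\,N,
\end{equation}
with constants independent of $\tau_0$ and $\tau_1$.
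\end{proposition}

\begin{proof}
By (\ref{change}) and the local theory for (\ref{bo}), the solution exists
near $\tau_1$ and continues while its $H^3$ norm is bounded. It is regular,
and it is even in $y_2$ by uniqueness. Fix $N_1\ge\max(N_0,9)$ with
$2(2N_1-8)>C_3$, where $C_3$ is from Lemma~\ref{lemma-high}. Suppose that
\begin{equation}\label{bootstrap}
\norm\eps_{H^3}\le e^{-N_1\tau}\qquad\text{on }[\tau_2,\tau_1]
\end{equation}
for some $\tau_2\in[\tau_\star,\tau_1)$. In particular, $\norm\eps_{H^3}\le b$.
We claim that on this interval, for $N\ge N_1$,
\begin{equation}\label{improve}
\norm\eps_{H^3}\le Me^{-N\tau}\quad\Longrightarrow\quad
\norm\eps_{H^3}\le C(M,N)e^{-(2N-8)\tau}.
\end{equation}
Indeed, $g=-\p_1(\eps^2)-\cE$ is then $O(e^{-2N\tau})$ in $H^1$.
Proposition~\ref{prop-linear} gives $\norm\eps\lesssim e^{-(2N-5)\tau}$, and
we integrate the inequality of Lemma~\ref{lemma-high}, with $k=3$, from
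$\tau_1$.

Since $2N_1-8>N_1$, (\ref{improve}) improves (\ref{bootstrap}) by the factor
$1/2$ when $\tau_0$ is large. By continuity, the solution exists and satisfies
(\ref{bootstrap}) on $[\tau_\star,\tau_1]$. Iterating (\ref{improve}), we get
(\ref{uniform}) for $k=3$. Lemma~\ref{lemma-high} then gives it for every $k$.
\end{proof}

\section{Choosing the initial data}\label{sect-data}

The initial data are obtained by letting $\tau_1\to\infty$.

\begin{lemma}\label{lemma-limit}
For large $\tau_0$, equation {\rm(\ref{nonlinear})} has a regular solution on
$[\tau_\star,\infty)$ that satisfies {\rm(\ref{uniform})}.
\end{lemma}

\begin{proof}
Let $\eps_i$ be the solution from Proposition~\ref{prop-nonlinear} with
$\tau_1=\tau_\star+i$. On compact intervals, $\eps_i^\sharp$ and, by the
equation, $\p_\tau\eps_i^\sharp$ are bounded in every $H^k$. By the Rellich
and Arzel\`a -- Ascoli theorems, a subsequence of $\eps_i^\sharp$ converges in
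every $H^k_{\rm loc}$, locally uniformly in $\tau$, and weakly in $H^k$ for
each $\tau$. The limit satisfies (\ref{uniform}) and the equation integrated
in time. Hence it is regular.
\end{proof}

\subsubsection*{End of the proof of Theorem~\ref{main}}

Let $\eps$ be as in Lemma~\ref{lemma-limit}, and let $w=W+\eps$. The change of
variables (\ref{change}) remains valid if $\lambda$ is multiplied by a
constant. We apply it to $Q+w$, with
\[
\lambda=e^{-(\tau-\tau_\star)},\qquad
t=\int_{\tau_\star}^\tau\frac{\lambda^2}b,\qquad
X=\int_{\tau_\star}^\tau\frac\lambda b .
\]
Recall that $be^{\theta\tau}$ has a positive limit and $\theta<1$. So both
integrals converge as $\tau\to\infty$. If $T$ is the limit of $t$, then
$(T-t)/\lambda^{2-\theta}$ has a finite positive limit. We obtain a solution
$u\in C^\infty([0,T),H^\infty)$ of (\ref{bo}) that satisfies (i).

By (\ref{W1}) and (\ref{uniform}),
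\[
\norm{u(0)-Q}_{H^k}=\norm{w(\tau_\star)}_{H^k}\le C_ke^{-4\delta\tau_0},
\]
which is less than $\epsilon$ for large $\tau_0$. Statement (ii) follows from
(\ref{W2}), (\ref{uniform}), and the embedding $W^{1,4}\subset L^\infty$.
Finally, $\norm{\p_\tau W^\sharp}=\norm{ZW}$ is integrable by (\ref{W1}). So
$w^\sharp$ converges in $L^2$, and since $X$ converges as well, (iii) holds.
Theorem~\ref{main} is proved.

\appendix

\section{Appendix: Decay and coercivity at the ground state}

\begin{lemma}\label{lemma-decay}
For all $\alpha$ and $j$, $|\p^\alpha\Lambda^jQ|\lesssim\ip y^{-3}$.
\end{lemma}

\begin{proof}
Iterating $Q=A^{-1}(Q^2)$ shows that $Q\in H^\infty$. The kernel of $A^{-1}$
is
\[
\mathcal K(y)=\frac1{2\pi}\int_0^\infty\frac{te^{-t}\,dt}{(t^2+|y|^2)^{3/2}} .
\]
It is integrable and $O(|y|^{-3})$, and
$|(y\cdot\nabla)^j\mathcal K|\lesssim\mathcal K$. So convolution with any
$(y\cdot\nabla)^j\mathcal K$ preserves the bound $O(\ip y^{-3})$. For $j=0$,
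the lemma follows by induction on $|\alpha|$ from
$\p^\alpha Q=\mathcal K*\p^\alpha(Q^2)$, since each product in
$\p^\alpha(Q^2)$ has a factor of lower order.

Suppose that the lemma holds for the powers of $\Lambda$ less than $j$, and
for all $\alpha$. Then $\p^\alpha\Lambda^jQ=O(\ip y^{-2})$, and so
$\p^\alpha\Lambda^i(Q^2)=O(\ip y^{-4})$ for $i\le j$. We conclude by applying
$j$ times the identity
$\Lambda(\mathcal K*g)=\bigl((y\cdot\nabla+2)\mathcal K\bigr)*g
+\mathcal K*\Lambda g$.
\end{proof}

The next lemma is a version of Weinstein's coercivity estimate \cite{We}.

\begin{lemma}\label{lemma-weinstein}
There are $c,C>0$ such that for $f\in H^{1/2}$, even in $y_2$,
\[
\ip{\cH f,f}\ge c\ip{Af,f}
-C\bigl(\ip{f,Q}^2+\ip{f,\Lambda Q}^2+\ip{f,\p_1Q}^2\bigr).
\]
\end{lemma}

\begin{proof}
We first show that $\cH\ge0$ on $Q^\perp$. Suppose that $f\perp Q$ and
$\ip{\cH f,f}<0$. By (\ref{chain}), the form of $\cH$ is nonpositive on the
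plane spanned by $f$ and $\Lambda Q$. This plane contains a nonzero vector
$a_1f+a_2\Lambda Q$ orthogonal to the negative eigenfunction, and such a
vector lies in $\ker\cH$. So $a_1\cH f=a_2Q$. Pairing with $f$ gives $a_1=0$,
and then $a_2=0$, a contradiction.

It suffices to prove the lemma when the three pairings vanish. If it failed,
there would be such functions $f_i$ with $\ip{Af_i,f_i}=1$ and
$\ip{\cH f_i,f_i}\to0$. A weak limit $f$ satisfies $2\int Qf^2=1$ and
$\ip{\cH f,f}\le0$. Thus $f\ne0$ minimizes the form on $Q^\perp$, and
$\cH f\in\R Q$. By Proposition~\ref{prop-fls}, $f$ is a combination of
$\Lambda Q$ and $\p_1Q$. But it is orthogonal to both.
\end{proof}

\section{Appendix: A smoothing operator with delay}

\begin{lemma}\label{lemma-smoothing}
Let $0<\kappa<1$ and $\tau_0\ge0$. There is a linear operator $\mathscr S$ on
states such that $(\mathscr S\bx)(\tau)$ depends only on the values
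$\bx(\sigma)$ with $\sigma\le\tau-e^{-\kappa\tau}$. If
$|\bx|_k(\sigma)\le e^{-\delta\sigma}$ for these $\sigma$, then
\[
|\mathscr S\bx|_{k+l}(\tau)\le C_{k,l}\,e^{(2l\kappa-\delta)\tau}.
\]
If $|\bx|_k\le M_k$ on $\R$ for every $k$, then
$|\mathscr S\bx-\bx|_k\le C_{k,N}e^{-N\tau}$ for all $k$ and $N$. The
constants do not depend on $\tau_0$.
\end{lemma}

\begin{proof}
By \cite[Chapter VI, \S3.2]{St}, there is a rapidly decreasing continuous
function on $[1,\infty)$ whose integral is $1$ and whose moments of all
positive integer orders vanish. Its multiplicative convolution with a smooth
probability density supported in $(1,2)$ is a Schwartz function $\psi$,
supported in $[1,\infty)$, with the same moments. Let $\Omega=e^{\kappa\tau}$
and
\[
(\mathscr S_0z)(\tau)=\int\psi(s)\,z(\tau-s/\Omega)\,ds .
\]
With $\varphi$ as in Lemma~\ref{lemma-correction}, we define
$\mathscr S(\beta,\rho)=(\mathscr S_0\beta,\varphi(|D|/\Omega)\rho_1)$, where
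$\rho_1^\sharp=\mathscr S_0\rho^\sharp$.

The quantity $|\bx|_k$ is a sum of weighted norms of the $\tau$-derivatives of
$\beta$ and of the Fourier transform of $\rho^\sharp$. Passing from the time
$\sigma=\tau-s/\Omega$ to the time $\tau$, in these weights and in
$e^{-\delta\sigma}$, costs at most $e^{2(\tau-\sigma)}$. Only $\sigma\ge0$
contributes. Treating $s\le\Omega$ and $s\ge\Omega$ separately, we see that
this factor is at most $e^2s^{2/\kappa}$, which the decay of $\psi$ absorbs.

The derivative $\p_\tau^j\mathscr S_0z$ equals $\mathscr S_0z^{(j)}$ plus a
linear combination of the terms
\[
\Omega^{-i}\int s^i\psi(s)\,z^{(j')}(\tau-s/\Omega)\,ds,\qquad
1\le i,\,j'\le j .
\]
An integration by parts in $s$ removes one derivative from $z$ at the cost of
a factor $\Omega$. The frequency cutoff does the same for the spatial
derivatives, and its iterated commutators with $Z$ are bounded multipliers
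supported in $\Omega\le|\eta|\le2\Omega$. This proves the first estimate.

For the second one, expand $z^{(j')}$ at $\tau$ by Taylor's formula, with
remainder of order $l$. The moment conditions show that
$\p_\tau^j(\mathscr S_0z-z)=O(\Omega^{-l})$ in the weighted norms. The
frequencies $|\eta|\ge\Omega$ also contribute $O(\Omega^{-l})$. Since $l$ is
arbitrary, the lemma follows.
\end{proof}

\section{Appendix: A positive commutator}

\begin{lemma}\label{lemma-commutator}
Let $\phi=\pi-\arctan y_1$ and $\varpi=\ip{y_1}^{-1}$. For every real
$f\in H^\infty$, with no symmetry assumed,
\[
2\ip{\phi f,\p_1Af}\ge\norm{|D|^{1/2}(\varpi f)}^2-C\norm f_{H^{-1/2}}^2 .
\]
\end{lemma}

\begin{proof}
We have $2\ip{\phi f,\p_1f}=\norm{\varpi f}^2\ge0$ and
$2\ip{\phi f,\p_1|D|f}=\ip{[\phi,\p_1|D|]f,f}$. Let
\[
p(\eta)=\p_{\eta_1}(\eta_1|\eta|)=|\eta|+\eta_1^2/|\eta|\ge|\eta| .
\]
It suffices to show that $[\phi,\p_1|D|]-\varpi\,p(D)\,\varpi$ is bounded from
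$H^{-1/2}$ to $H^{1/2}$. Both operators preserve $\eta_2$. Since
$\phi'=-\varpi^2$, their Fourier kernels between the frequencies $\eta-se_1$
and $\eta+se_1$ are, respectively,
\[
\int w_s(t)\,dt\cdot\frac12\int_{-1}^1p(\eta+t'se_1)\,dt'
\qquad\text{and}\qquad\int w_s(t)\,p(\eta+te_1)\,dt,
\]
where $w_s(t)=(2\pi)^{-2}\hat\varpi(s-t)\hat\varpi(s+t)$ is even in $t$.
Moreover,
\[
|p(\eta+te_1)+p(\eta-te_1)-2p(\eta)|\lesssim\ip t^2\ip\eta^{-1}.
\]
This follows from Taylor's formula if $|\eta|\ge2\ip t$, and from the
Lipschitz continuity of $p$ otherwise. Hence the difference of the two kernels
is bounded by
\[
C\ip{\eta+se_1}^{-1/2}\ip{\eta-se_1}^{-1/2}\cdot
\ip s^3\int\ip t^2|w_s(t)|\,dt .
\]
The function $\hat\varpi$ is integrable and decays exponentially, so the last
factor is integrable in $s$. Young's inequality completes the proof.
\end{proof}

\end{document}
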